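\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Cx{\mathbb{C}}
\newcommand\bS{\mathbb{S}}
\newcommand\bL{\mathbb{L}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}
\newcommand\eps{\epsilon}
\newcommand\Alg{\mathrm{Alg}}
\newcommand\Set{\mathrm{Set}}
\newcommand\Ex{\mathrm{Ex}}
\newcommand\Map{\mathrm{Map}}
\newcommand\Spec{\mathrm{Spec}\,}
\newcommand\im{\mathrm{Im}\,}
\newcommand\by{\times}
\newcommand\ten{\otimes}

\begin{document}

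\begin{abstract}
The representability theorems of Artin and Lurie require a Noetherian base with geometrically regular formal fibres. We give necessary and sufficient conditions, valid over every commutative ring, for a limit-preserving stack or $n$-stack to be algebraic. All of the conditions are exactness properties. They involve no obstruction theory and no representability hypothesis on the diagonal. Effectivity of formal deformations, which is insufficient in this generality, is replaced by preservation of products of strictly Henselian rings over their residue field. As consequences, we obtain a representability theorem for derived stacks over any ring, and a converse to Bhatt's theorem on points of algebraic spaces with values in products.
\end{abstract}

\title{Representability over arbitrary base rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

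\section*{Introduction}

Artin's criteria (\cite{Artin1}, \cite{Artin2}) recognise an algebraic stack from its deformation theory. One builds a formal versal deformation, makes it effective over a complete local ring, and then approximates it by a family of finite type. The last two steps restrict the base. Artin took it to be of finite type over a field or an excellent Dedekind domain, and Conrad and de Jong (\cite{CdJ}) used Popescu's theorem to allow any excellent ring. The later criteria of \cite{Hall}, \cite{HR} and \cite{Stacks}, and Lurie's theorem for derived $n$-stacks (\cite{Lurie}), likewise need a Noetherian base satisfying a G-ring hypothesis. Over any other base, these theorems apply only after the functor has been descended to a good subring, together with all of its deformation-theoretic properties.

This paper solves the problem of characterising algebraic stacks locally of finite presentation over an arbitrary ring. As far as we know, it gives the first criterion of Artin's type for such stacks which places no restriction on the base.

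The usual axioms cannot simply be retained. They are already insufficient over a non-discrete valuation ring of rank one, and over other valuation rings they remain insufficient when effectivity is imposed for every adically complete ring (Example \ref{valex}). Our replacement comes from Schlessinger's conditions (\cite{Sch}), by allowing infinitely many factors. Given ring homomorphisms $A_i \to B$, write $\prod_B A_i$ for their fibre product over $B$. The main result, Theorem \ref{main}, says that an \'etale $n$-stack $F$ which preserves filtered colimits is algebraic if and only if it preserves the following limits:
\begin{enumerate}
\item $A\by_BC$, for $A \to B$ a square-zero extension;
\item $\prod_BA_i$, for any family of square-zero extensions $A_i \to B$;
\item $\prod_kA_i$, for any family of strictly Henselian local rings with residue field $k$.
\end{enumerate}
The first condition is homogeneity, in the homotopical form used in \cite{Pridham}. The second yields openness of versality; the idea of deducing this from compatibility with products is due to Hall (\cite{Hall}), and also appears in \cite{Stacks}. The third condition replaces both effectivity and the hypotheses on the base.

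The difficulty is to produce a smooth chart when the base has no approximation theorem. The product conditions give a finitely presented scheme $X \to F$, usually far from smooth, together with an \'etale-local endomorphism over $F$ which kills the relative obstructions. Although we cannot descend $F$ to a subring of finite type over $\Z$, we can descend this endomorphism. Over that subring it has a stable image, which is a formal retract of $X$, and Popescu's theorem applies to the retract. Proposition \ref{approx} shows that the resulting approximation retains enough information after base change, and Proposition \ref{chart} deduces that it is smooth over $F$.

Because the conditions are exactness properties, any limit of algebraic $n$-stacks is algebraic as soon as it preserves filtered colimits (Corollary \ref{limits}). Corollary \ref{local} reduces algebraicity to the reduced local rings of the base, so that the classical criteria become applicable over rings such as $\mathcal{O}_{\Cx_p}/p^r$. Corollary \ref{spaces} characterises finitely presented algebraic spaces, giving a converse to \cite{Bhatt} Theorem 1.3, and Theorem \ref{derived} treats derived stacks.

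Condition (3) expresses local boundedness, and for a given moduli problem it may well be harder to check than formal effectivity. We do not decide whether effectivity for all adically complete rings would be enough over bases of finite Krull dimension.

The paper is organised as follows.

Section \ref{exactsn} introduces the three conditions, shows that algebraic stacks satisfy them, and gives examples.

In Section \ref{chartsn}, we construct formally smooth charts. This section makes no use of descent or of the diagonal.

Section \ref{repsn} then establishes the representability theorem and its consequences.

\section{Exactness properties of geometric stacks}\label{exactsn}

Fix a commutative ring $R$. Write $\Alg_R$ for the category of $R$-algebras, $s\Alg_R$ for simplicial $R$-algebras, and $\bS$ for simplicial sets. Limits and fibres in $\bS$ are always taken in the homotopy sense. Readers interested only in ordinary stacks may replace $\bS$ with groupoids.

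\subsection{Background}

For $n \ge -2$, an $n$-stack over $R$ will mean a functor $F:\Alg_R \to \bS$ which takes $n$-truncated values and satisfies \'etale descent. Thus the only $(-2)$-stack is $\Spec R$.

\begin{definition}
Given $S \in \Alg_R$ and $x,y \in F(S)$, define $F_{x,y}:\Alg_S \to \bS$ by letting $F_{x,y}(A)$ be the space of paths in $F(A)$ between the images of $x$ and $y$.
\end{definition}

These are the fibres of the diagonal of $F$. They are $(n-1)$-stacks when $F$ is an $n$-stack and $n \ge -1$.

Geometric stacks are defined inductively, as in \cite{hag2} up to a change of indexing. The $0$-geometric stacks are the disjoint unions of affine schemes. A stack $F$ is $(m+1)$-geometric if every $F_{x,y}$ is $m$-geometric and $F$ has an atlas, meaning a family of smooth morphisms $\Spec C_{\alpha} \to F$ which is jointly surjective for the \'etale topology. Here, $\Spec C \to F$ is smooth if for all $\Spec S \to F$, the stack $\Spec C\by_F\Spec S$ has an atlas of smooth $S$-schemes. A stack is geometric, or algebraic, if it is $m$-geometric for some $m$. The geometric $0$-stacks and $1$-stacks are the algebraic spaces and Artin stacks of \cite{Stacks}.

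The following is needed only for the necessity of our conditions, and for the derived theorem. A homotopy-preserving functor $F:s\Alg_R \to \bS$ is said to have an obstruction theory (\cite{hag2} \S 1.4.2) if it has two properties.
\begin{enumerate}
\item For each $x \in F(B)$ there is a homologically bounded below $B$-complex $\bL_x$, compatible with base change, such that the fibre of $F(B\oplus M) \to F(B)$ over $x$ is naturally $\Map_B(\bL_x,M)$ for all simplicial $B$-modules $M$.
\item $F$ preserves the homotopy fibre product $B\by^h_{B\oplus M}B$ of any derivation with the zero derivation, whenever $\pi_0M=0$.
\end{enumerate}
The functor is nilcomplete if it preserves limits of Postnikov towers. Write $\pi^0F$ for its restriction to $\Alg_R$.

\begin{theorem}\label{hag}
Every geometric stack is of the form $\pi^0F$ for a geometric derived stack $F$. A homotopy-preserving \'etale hypersheaf $F:s\Alg_R\to\bS$ is a geometric derived stack if and only if $\pi^0F$ is geometric, $F$ is nilcomplete, and $F$ has an obstruction theory.
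\end{theorem}
\begin{proof}
\cite{hag2} Proposition 2.2.4.4 and Theorem C.0.9, the latter being due to Lurie.
\end{proof}

\subsection{Homogeneity and products}

\begin{definition}\label{conds}
Take a functor $F:\Alg_R \to \bS$.
\begin{enumerate}
\item Say that $F$ is \emph{homogeneous} if
\[
F(A\by_BC) \to F(A)\by_{F(B)}F(C)
\]
is an equivalence whenever $A \to B$ is a surjection with square-zero kernel.

\item Say that $F$ \emph{preserves square-zero products} if
\[
F\Big(\prod\nolimits_BA_i\Big) \to \prod\nolimits_{F(B)}F(A_i)
\]
is an equivalence for every set of square-zero extensions $A_i \to B$.

\item Say that $F$ \emph{preserves Henselian products} if the same map is an equivalence whenever $B=k$ is a separably closed field and the $A_i$ are Henselian local $R$-algebras with residue field $k$.
\end{enumerate}
\end{definition}

Note that $\prod_BA_i$ is again a square-zero extension of $B$ in the second case. In the third case it is again Henselian local with residue field $k$, since simple roots can be lifted in each factor. All three properties pass from $F$ to the functors $F_{x,y}$, as does preservation of filtered colimits.

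\begin{lemma}\label{obs}
If $F:s\Alg_R \to \bS$ has an obstruction theory, then $\pi^0F$ is homogeneous and preserves square-zero products.
\end{lemma}
\begin{proof}
A square-zero extension $A \to B$ with kernel $M$ is functorially of the form $B\by^h_{B\oplus M[1]}B$, where $M[1]$ has $M$ in homological degree $1$. The fibre of $F(A) \to F(B)$ over $x$ is therefore the space of paths from $0$ to a point of $\Map_B(\bL_x,M[1])$, functorially in the extension.

If $x$ is the image of $y \in F(C)$, then $\Map_C(\bL_y,M[1])\simeq \Map_B(\bL_x,M[1])$, which gives homogeneity. The statement for products holds because $\Map_B(\bL_x,-)$ preserves products.
\end{proof}

\begin{lemma}\label{hensel}
Let $U \to F$ be a smooth morphism from an affine scheme to a geometric stack, and let $A$ be a Henselian local $R$-algebra with separably closed residue field $k$. Then
\[
U(A) \to F(A)\by_{F(k)}U(k)
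\]
is surjective on $\pi_0$.
\end{lemma}
\begin{proof}
A point of the target gives a $k$-point of $U\by_F\Spec A$. This lifts to an atlas consisting of smooth $A$-schemes, where it extends to an $A$-point by Hensel's lemma.
\end{proof}

\begin{proposition}\label{necessary}
Every geometric stack $F$ is homogeneous, and preserves square-zero and Henselian products.
\end{proposition}
\begin{proof}
The first two properties follow from Theorem \ref{hag} and Lemma \ref{obs}.

The third is clear for $0$-geometric stacks, since all of the rings involved are local. Assume it for $m$-geometric stacks, and let $F$ be $(m+1)$-geometric. Set $A=\prod_kA_i$, fix $x \in F(k)$, and lift $x$ to $u \in U(k)$, for a member $U$ of an atlas. Using subscripts for the fibres over these points, we must show that
\[
\gamma: F_x(A) \to \prod_i F_x(A_i)
\]
is an equivalence. By Lemma \ref{hensel}, the set $U_u(A)=\prod_iU_u(A_i)$ surjects onto $\pi_0$ of both sides. For any two elements of this set, $\gamma$ induces an equivalence on spaces of paths between their images, by the inductive hypothesis for $U\by_FU$. Hence $\gamma$ is an equivalence.
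\end{proof}

\subsection{Examples}

\begin{example}\label{valex}
Let $V$ be a valuation ring with maximal ideal $\m \neq 0$. Define a subfunctor $F$ of $\Spec V$ by letting $F(A)$ be a point if $V \to A$ has non-zero kernel, and empty otherwise. This is an \'etale sheaf which preserves filtered colimits. It is invariant under nilpotent extensions, so $A \mapsto F(\pi_0A)$ is nilcomplete and has an obstruction theory, with $\bL=0$.

However, $F$ is not geometric. If $V'$ is a strict Henselisation of $V$ with residue field $k$, then $F(V'/aV')$ is a point for each non-zero $a \in \m$. Since $V$ injects into the fibre product of these rings over $k$, the functor does not preserve Henselian products.

If $V$ is non-discrete of rank one, then $\m=\m^2$, so a local homomorphism from $V$ to a Noetherian local ring kills $\m$. Thus $F(A)=\varprojlim F(A/\m_A^j)$ for all complete Noetherian local $V$-algebras $A$, which is the classical effectivity axiom.

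If instead $V$ has no prime of height one, then $\bigcap_j a^jV\neq 0$ for all $a \ne 0$. In that case $F(A)=\varprojlim F(A/I^j)$ for \emph{every} $V$-algebra $A$ which is complete with respect to an ideal $I$.
\end{example}

\begin{example}
The condition on square-zero products cannot be dropped, as is shown by a variant of Artin's examples in \cite{Artin1}. Let $B=\Cx[t]$ and $M_i=B/(t-i)$, and set
\[
F=\varinjlim_r \Spec (B\oplus M_1\oplus\ldots\oplus M_r).
\]
This sheaf is homogeneous and preserves filtered colimits. It preserves Henselian products, because on local rings deforming a given point it agrees with a single term of the colimit. But the obvious elements of the sets $F(B\oplus M_i)$ do not come from $F(B\oplus\prod_iM_i)$.
\end{example}

\section{Formally smooth charts}\label{chartsn}

Throughout this section, $F:\Alg_R \to \bS$ is a homogeneous functor which preserves filtered colimits and square-zero products.

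\subsection{Algebras over a functor}

\begin{definition}
An $F$-algebra is an $R$-algebra $A$ equipped with a point $\xi_A \in F(A)$. A morphism of $F$-algebras is an $R$-algebra homomorphism $f:A \to A'$ together with a path from $f_*\xi_A$ to $\xi_{A'}$. An $F$-algebra is finitely presented if its underlying $R$-algebra is so.
\end{definition}

Thus $F$-algebras form the $\infty$-category opposite to that of affine schemes over $F$. Lifts, sections, and morphisms over a given $F$-algebra are understood in this $\infty$-category. We reserve the word ``homomorphism'' for maps of the underlying algebras. Three formal observations will be used repeatedly.
\begin{enumerate}
\item If $B$ is an $F$-algebra, then $F$-algebras under $B$ are equivalent to ordinary $B$-algebras. Every commutative diagram of $B$-algebras is thus a diagram of $F$-algebras.

\item If $F$ preserves the limit of the $R$-algebras underlying a diagram of $F$-algebras, then that limit is also the limit in $F$-algebras.

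\item Because $F$ preserves filtered colimits, every $F$-algebra is a filtered colimit of finitely presented $F$-algebras, and $\Map(B,-)$ preserves filtered colimits when $B$ is finitely presented.
\end{enumerate}

\begin{definition}
An $F$-algebra $C$ is formally smooth if for every square-zero extension $A \to \bar{A}$ of $F$-algebras, every morphism $C \to \bar{A}$ lifts to $A$. A \emph{chart} for $F$ is a finitely presented formally smooth $F$-algebra.
\end{definition}

\subsection{Square-zero extensions}

\begin{lemma}\label{plus}
Every finitely presented $F$-algebra $B$ has a square-zero extension $B^+ \to B$, with $B^+$ a finitely presented $F$-algebra, satisfying the following property. For every square-zero extension $A \to \bar{A}$ of $F$-algebras and every morphism $B \to \bar{A}$, the composite $B^+ \to \bar{A}$ lifts to $A$.
\end{lemma}
\begin{proof}
By homogeneity we may replace $A$ with $A\by_{\bar{A}}B$, so we need only consider square-zero extensions of $B$ itself.

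The finitely presented square-zero extensions $E \to B$ form a set, up to equivalence. If none has the required property, choose for each $E$ a square-zero extension $A_E \to B$ admitting no morphism from $E$ over $B$. Then $A=\prod_BA_E$ is an $F$-algebra, and is a square-zero extension of $B$.

Choose a morphism $E' \to A$ from a finitely presented $F$-algebra, such that $E' \to B$ is surjective. The kernel $J$ of this surjection is finitely generated, and $J^2$ maps to zero in $A$. Hence $E=E'/J^2$ is a finitely presented square-zero extension of $B$ with morphisms $E \to A \to A_E$ over $B$. This is a contradiction.
\end{proof}

The next lemma is a form of Nakayama's lemma for half-exact functors (compare \cite{OB} and \cite{Hall}).

\begin{lemma}\label{nak}
Let $C$ be a finitely presented $F$-algebra, and $C \to k$ a homomorphism to a field, with kernel $\fp$. Assume that every square-zero extension $C' \to C$ of $F$-algebras whose kernel is the $C$-module $k$ has a section. Then $C[1/g]$ is a chart for some $g \notin \fp$.
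\end{lemma}
\begin{proof}
For a $C$-module $M$, let $\Ex(M)$ be the set of equivalence classes of square-zero extensions of the $F$-algebra $C$ by $M$. Pushout makes $\Ex$ into a functor. By homogeneity it preserves finite products, so it is an additive functor to abelian groups. A class vanishes precisely when the extension has a section.

The functor is half-exact. Indeed, take an extension $E$ by $M$ and a submodule $M' \subset M$, and assume that $E/M' \to C$ has a section. Then $E\by_{E/M'}C$ is an $F$-algebra by homogeneity, and is an extension by $M'$ whose pushout is $E$.

Now let $M$ be the kernel of $C^+ \to C$, which is finitely generated, and let $e \in \Ex(M)$ be the class of $C^+$. By Lemma \ref{plus}, every class in every $\Ex(M')$ is a pushout of $e$. Write $e_{\fp}$ for the image of $e$ in $\Ex(M_{\fp})$.

The $C$-module $M_{\fp}/\fp M_{\fp}$ is a direct summand of some $k^r$, so $\Ex(M_{\fp}/\fp M_{\fp})=0$. Thus $e_{\fp}$ comes from $\Ex(\fp M_{\fp})$, and there is an endomorphism $u$ of $M_{\fp}$ with image in $\fp M_{\fp}$ such that $u_*e_{\fp}=e_{\fp}$. By Nakayama's lemma, $1-u$ is a surjective endomorphism of a finitely generated module, so is invertible. Therefore $e_{\fp}=0$.

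It follows that $C \to C_{\fp}$ lifts to $C^+_{\fp}$. Since $C$ is finitely presented, $C \to C[1/g]$ lifts to $C^+[1/g]$ for some $g \notin \fp$, giving a section $s:C[1/g] \to C^+[1/g]$. Finally, take a square-zero extension $A \to \bar{A}$ and a morphism $C[1/g] \to \bar{A}$. The lift $C^+ \to A$ of Lemma \ref{plus} inverts $g$, and composing it with $s$ gives the required lift.
\end{proof}

\subsection{Stable images}

The results of this subsection concern only rings.

\begin{lemma}\label{fitting}
Let $(\hat{B},\m)$ be a complete Noetherian local ring, and let $\phi$ be a local endomorphism inducing the identity on the residue field. Then $\hat{B}=\n\oplus \hat{N}$ for an ideal $\n$ and a subring $\hat{N}$, both preserved by $\phi$, such that $\phi$ is bijective on $\hat{N}$ and $\phi^r(\n)\subset \m^2$ for $r \gg 0$. Elements fixed by $\phi$ lie in $\hat{N}$.
\end{lemma}
\begin{proof}
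Consider the $\Z[\phi]$-modules $G$ for which $G \to G[\phi^{-1}]$ is surjective, with kernel killed by a power of $\phi$. For such a module we have $G=\ker \phi^r\oplus \im\phi^r$ for $r \gg 0$, with $\phi$ bijective on the second summand, and this decomposition is functorial. By the snake lemma, these modules are closed under extensions.

On each $\m^j/\m^{j+1}$, the map $\phi$ is a linear endomorphism of a finite-dimensional vector space, so Fitting's lemma shows that it has the property above. Hence so does each $\hat{B}/\m^j$, which thus decomposes as the sum of an ideal and a subring. Now take the limit over $j$.
\end{proof}

Fix a separably closed field $k$ over $R$, and write $k[\eps]$ for the dual numbers. Suppose that we are given homomorphisms
\[
B \longleftarrow B^+ \longrightarrow E \stackrel{\psi}{\longleftarrow} B
\]
of finitely presented $R$-algebras, all augmented to $k$, with $B^+ \to B$ surjective and $B^+ \to E$ \'etale. The augmentations need not be surjective.

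\begin{definition}\label{Psidef}
Given a homomorphism $\theta:B \to k[\eps]$ over $k$, the composite $B^+ \to B\to k[\eps]$ extends uniquely to a homomorphism $E \to k[\eps]$ over $k$. Define $\Psi(\theta):B \to k[\eps]$ to be the composite of this extension with $\psi$.
\end{definition}

We will use Popescu's theorem (\cite{Popescu}; \cite{Stacks} Tag 07GC), which says that if $P \to P'$ is a regular homomorphism of Noetherian rings, then $P'$ is a filtered colimit of smooth $P$-algebras. Its use for approximating a presentation of a complete local ring follows \cite{CdJ} and \cite{Lurie}.

\begin{proposition}\label{approx}
In the situation above, there is a finitely presented $B$-algebra $C$, augmented to $k$, with the following properties.
\begin{enumerate}
\item\label{tangent} For every $\theta:B \to k[\eps]$ over $k$, some iterate $\Psi^r(\theta)$ extends to a homomorphism $C \to k[\eps]$ over $k$.

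\item\label{obstruction} Let $C' \to C$ be a square-zero extension of $R$-algebras with kernel $k$. If $B^+ \to C$ lifts to $C'$, then $C' \to C$ has a section.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite{EGA} \S 8 and Proposition 17.7.8, our diagram is the base change of a diagram
\[
B_0 \longleftarrow B_0^+ \longrightarrow E_0 \stackrel{\psi_0}{\longleftarrow} B_0
\]
over a finitely generated subring $R_0 \subset R$, with the first map surjective and the second \'etale. The augmentations restrict to this diagram.

Let $k_0\subset k$ be the separable closure of the field generated by the image of $B_0$; it contains the image of $E_0$. Let $\hat{B}$ be the completion of the strict Henselisation of $B_0$ at $k_0$. Any homomorphism over $k_0$ from $B_0$ to a complete local ring with residue field $k_0$ extends uniquely to a local homomorphism on $\hat{B}$ over $k_0$.

The map $B_0^+ \to \hat{B}$ extends uniquely to $E_0 \to \hat{B}$ over $k_0$. Its composite with $\psi_0$ then extends to a local $R_0$-algebra endomorphism $\phi$ of $\hat{B}$, inducing the identity on $k_0$. Apply Lemma \ref{fitting} to write $\hat{B}=\n\oplus\hat{N}$, and let $q:\hat{B} \to \hat{N}$ be the projection. Thus $q\phi$ restricts to an $R_0$-algebra automorphism of $\hat{N}\subset \hat{B}$.

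We next approximate $\hat{N}$. Choose a surjection $P \to B_0$ from a finitely generated polynomial $R_0$-algebra, and let $\hat{P}$ be the completion of its strict Henselisation at $k_0$. Let $f_1,\ldots,f_s$ be a minimal set of generators for the kernel $\fa$ of the surjection $\hat{P} \to \hat{B} \to \hat{N}$.

Since $P$ is of finite type over $\Z$, the map $P \to \hat{P}$ is regular, so $\hat{P}$ is a filtered colimit of smooth $P$-algebras $Q$. Choose $Q$ so that the $f_i$ lift to $Q$, and so that $\ker(P \to B_0)$ maps into the ideal generated by these lifts. Set
\[
N:=Q/(f_1,\ldots,f_s), \qquad C:=N\ten_{R_0}R.
\]
We have maps $B_0 \to N \to \hat{N} \to k$, so $C$ is a finitely presented $B$-algebra augmented to $k$.

To prove (\ref{tangent}), note that $\theta|_{B_0}$ extends to $\hat{\theta}:\hat{B} \to k_0\oplus k\eps$, and that the map associated in this way to $\Psi(\theta)$ is $\hat{\theta}\phi$. Since $\hat{\theta}$ kills $\m^2$, the map $\hat{\theta}\phi^r$ kills $\n$ for $r \gg 0$, so factors through $q$. Restricting to $N$ and extending $R$-linearly gives the required homomorphism on $C$.

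To prove (\ref{obstruction}), set $N':=C'\by_CN$, a square-zero extension of $N$ by $k$. It suffices to find an $R_0$-algebra section of $N' \to N$. As $Q$ is smooth over $R_0$, the map $Q \to N$ lifts to some $\sigma:Q \to N'$, and $N'$ is the pushout of the extension $Q \to N$ along $\sigma:(f_1,\ldots,f_s) \to k$. Because the $f_i$ generate $\fa$ minimally, there is a $\hat{P}$-linear map $\lambda:\fa \to k$ with $\lambda(f_i)=\sigma(f_i)$. Let
\[
\hat{N}':=(\hat{P}\oplus k)/\{(a,-\lambda(a))\,:\,a \in \fa\}
\]
be the corresponding square-zero extension of $\hat{N}$ by $k$. By construction,
\[
N'\cong \hat{N}'\by_{\hat{N}}N,
\]
so we need only split $\hat{N}' \to \hat{N}$.

The ring $\hat{N}'$ is a trivial square-zero extension of $\hat{P}/\ker\lambda$ by a $k_0$-vector space, so it is complete local with residue field $k_0$. The given lift of $B^+$ yields maps $B_0^+ \to N' \to \hat{N}'$, and the composite extends to $E_0$ by Hensel's lemma. Composing with $\psi_0$ gives $B_0 \to \hat{N}'$, which extends to a map $\hat{B} \to \hat{N}'$. By uniqueness of these extensions, this map lifts $q\phi$. Its restriction to $\hat{N}\subset\hat{B}$ therefore lifts an automorphism of $\hat{N}$, so $\hat{N}' \to \hat{N}$ has a section.
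\end{proof}

\subsection{Bounded functors}

\begin{definition}
Let $k$ be an $F$-algebra which is a separably closed field. A \emph{neighbourhood} of $k$ is a surjective morphism $A \to k$ of $F$-algebras, with $A$ Henselian local. Say that $F$ is \emph{bounded} if for every such $k$, there is a finitely presented $F$-algebra $B$ over $k$ admitting a morphism over $k$ to every neighbourhood of $k$.
\end{definition}

The following argument, like that of Lemma \ref{plus}, is modelled on Freyd's construction of weakly initial objects (\cite{MacLane} \S V.6).

\begin{lemma}\label{bounded}
If $F$ preserves Henselian products, then it is bounded.
\end{lemma}
\begin{proof}
Suppose that boundedness fails at $k$. For each equivalence class of finitely presented $F$-algebras $B$ over $k$, choose a neighbourhood $A_B$ admitting no morphism from $B$ over $k$. The product $\prod_kA_B$ is an $F$-algebra over $k$, so it receives a morphism from some finitely presented $F$-algebra $B$. Projecting to the factor $A_B$ gives a contradiction.
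\end{proof}

\begin{proposition}\label{chart}
Assume that $F$ is bounded. Let $k$ be an $F$-algebra which is a separable closure of a residue field of a finitely presented $R$-algebra. Then there is a morphism from a chart to $k$.
\end{proposition}
\begin{proof}
Choose $B \to k$ as in the definition of boundedness. Neighbourhoods surject onto $k$, so we may adjoin finitely many polynomial variables to $B$, with arbitrary images in $k$. We may thus assume that $k$ is separable algebraic over the field generated by the image of $B$.

Take $B^+$ as in Lemma \ref{plus}. Its strict Henselisation at $k$ is a neighbourhood of $k$, so receives a morphism from $B$ over $k$. By finite presentation, this comes from a morphism $\psi:B \to E$ of $F$-algebras over $k$, with $E$ \'etale over $B^+$. Let $C$ be given by Proposition \ref{approx}. It is a $B$-algebra, and hence an $F$-algebra over $k$. By Lemma \ref{nak}, it suffices to find a section of each square-zero extension $C' \to C$ of $F$-algebras with kernel $k$.

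By Lemma \ref{plus}, the map $B^+ \to C$ lifts to $C'$. Proposition \ref{approx}(\ref{obstruction}) therefore gives an isomorphism $C'\cong C\by_kk[\eps]$ of $R$-algebras over $C$. Give $k[\eps]$ the $F$-algebra structure induced from $C'$. By homogeneity, $C'$ is then the fibre product $C\by_kk[\eps]$ of $F$-algebras, so a section is the same as a morphism $C \to k[\eps]$ of $F$-algebras over $k$.

Now $k[\eps]$ is a neighbourhood of $k$, so there is a morphism $\theta:B \to k[\eps]$ over $k$. Because $\psi$ is a morphism of $F$-algebras over $k$, and $E$ has the structure induced from $B^+$, the construction of Definition \ref{Psidef} takes morphisms over $k$ to morphisms over $k$. By Proposition \ref{approx}(\ref{tangent}), the homomorphism underlying some $\Psi^r(\theta)$ extends to $C$. Since the $F$-algebra structure of $C$ is induced from $B$, this extension is the morphism required.
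\end{proof}

\section{Representability}\label{repsn}

\subsection{The main theorem}

\begin{lemma}\label{atlas}
Let $F$ be a bounded homogeneous $n$-stack which preserves filtered colimits and square-zero products. Assume that every $F_{x,y}$ is $m$-geometric and has an atlas of charts. Then $F$ is $(m+1)$-geometric and has an atlas of charts.
\end{lemma}
\begin{proof}
Take a chart $C$ and a morphism $\Spec S \to F$. The stack $Y=\Spec C\by_F\Spec S$ is of the form $F_{x,y}$ over $C\ten_RS$, so has an atlas of charts $D$. Because $C$ is formally smooth, $Y$ has the infinitesimal lifting property over $S$. Each $D$ is therefore formally smooth and finitely presented over $S$, and hence smooth. Thus $\Spec C \to F$ is smooth.

It remains to show that every morphism $\Spec S \to F$ lifts \'etale locally to charts. We may assume that $S$ is finitely presented. Let $\fp$ be a prime of $S$, and $k$ a separable closure of its residue field. Proposition \ref{chart} gives a chart $C$ for which $Y$ has a $k$-point over $\fp$. This point lifts to one of the smooth $S$-schemes $\Spec D$, which then has a section over an \'etale neighbourhood of $\fp$.
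\end{proof}

\begin{theorem}\label{main}
Let $R$ be any commutative ring, and let $F:\Alg_R \to \bS$ be an $n$-stack which preserves filtered colimits. Then $F$ is geometric if and only if the following conditions hold:
\begin{enumerate}
\item $F$ is homogeneous;
\item $F$ preserves square-zero products;
\item $F$ preserves Henselian products.
\end{enumerate}
In that case $F$ has an atlas of charts, so is locally of finite presentation over $R$.
\end{theorem}
\begin{proof}
The conditions are necessary by Proposition \ref{necessary}.

Conversely, we show by induction on $n$, for all base rings simultaneously, that they make $F$ an $(n+2)$-geometric stack with an atlas of charts. This is clear for $n=-2$. For $n>-2$, each $F_{x,y}$ is an $(n-1)$-stack satisfying the same hypotheses, so is $(n+1)$-geometric with an atlas of charts. Since $F$ is bounded by Lemma \ref{bounded}, Lemma \ref{atlas} completes the induction.
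\end{proof}

\begin{corollary}\label{limits}
If a homotopy limit or retract of geometric $n$-stacks over $R$ preserves filtered colimits, then it is a geometric $n$-stack, locally of finite presentation.
\end{corollary}
\begin{proof}
Descent, truncatedness and the conditions of Definition \ref{conds} are stable under homotopy limits and retracts. Apply Proposition \ref{necessary} and Theorem \ref{main}.
\end{proof}

\subsection{Changing the base}

\begin{proposition}\label{nil}
Let $F$ be a homogeneous $n$-stack over $R$ which preserves filtered colimits and square-zero products, and let $I \subset R$ be an ideal of nilpotent elements. If the restriction of $F$ to $\Alg_{R/I}$ is geometric, then so is $F$.
\end{proposition}
\begin{proof}
The hypotheses pass to the functors $F_{x,y}$. By induction on $n$ and Lemma \ref{atlas}, it therefore suffices to show that $F$ is bounded.

Fix a separably closed field $k$ which is an $F$-algebra. By Theorem \ref{main}, there is a chart $\bar{C} \to k$ for the restriction of $F$ to $\Alg_{R/I}$. Since $F$ preserves filtered colimits, we may write $\bar{C}=C/IC$ for a finitely presented $F$-algebra $C$.

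The extension $C^+/IC^+ \to \bar{C}$ has a section. Hence there is a finitely generated ideal $J \subset I$ for which $C \to C/JC$ lifts to $C^+/JC^+$. By Lemma \ref{plus}, morphisms from $C$ then lift along all nilpotent extensions of $F$-algebras killed by $J$. Choose $s$ with $J^{2^s}=0$, and let $B$ be obtained from $C$ by applying $(-)^+$ a total of $s$ times.

If $A$ is a neighbourhood of $k$, then Lemma \ref{hensel} gives a morphism $C \to A/IA$ over $k$. This factors through $A/J'A$ for some finitely generated ideal $J'$ with $J \subset J'\subset I$. As $J'$ is nilpotent, it lifts to $A/JA$. Repeated use of Lemma \ref{plus} now gives a morphism $B \to A$ over $k$.
\end{proof}

\begin{corollary}\label{local}
Let $F$ be a homogeneous $n$-stack over $R$ which preserves filtered colimits and square-zero products. Then $F$ is geometric if and only if its restriction to $(R_{\fp})_{\mathrm{red}}$-algebras is geometric for every prime $\fp$ of $R$.
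\end{corollary}
\begin{proof}
Necessity is clear. Conversely, Proposition \ref{nil} shows that the restriction of $F$ to each $\Alg_{R_{\fp}}$ is geometric. A Henselian product over $k$ involves only $R_{\fp}$-algebras, for $\fp=\ker(R \to k)$. Thus $F$ preserves Henselian products, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
When the rings $(R_{\fp})_{\mathrm{red}}$ are excellent, the restrictions in Corollary \ref{local} can be tested with the classical criteria, which ask for effectivity only over complete Noetherian local rings. This covers every finitely generated algebra over a zero-dimensional ring, and in particular over $\mathcal{O}_{\Cx_p}/p^r$. By Example \ref{valex}, classical effectivity is not enough over $\mathcal{O}_{\Cx_p}$ itself.
\end{remark}

\subsection{Algebraic spaces}

\begin{corollary}\label{spaces}
An \'etale sheaf $F:\Alg_R \to \Set$ is an algebraic space of finite presentation over $R$ if and only if it preserves filtered colimits, arbitrary products, and the fibre products $A\by_BC$ for which $A \to B$ is surjective.
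\end{corollary}
\begin{proof}
Finitely presented algebraic spaces preserve filtered colimits. Being quasi-compact and quasi-separated, they preserve products by \cite{Bhatt} Theorem 1.3. They preserve the stated fibre products because $\Spec(A\by_BC)$ is the corresponding pushout in the category of algebraic spaces (\cite{TT}).

Conversely, for surjections $A_i \to B$ we have
\[
\prod\nolimits_BA_i=\Big(\prod_iA_i\Big)\by_{\prod_iB}B.
\]
Hence $F$ satisfies the conditions of Theorem \ref{main}, and is an algebraic space locally of finite presentation. If $\{\Spec C_{\alpha}\}$ is an atlas, then its members all factor through a single morphism $\Spec \prod_{\alpha}C_{\alpha} \to F$. This morphism is surjective, so $F$ is quasi-compact. The same argument applies to each $F_{x,y}$, so $F$ is quasi-separated.
\end{proof}

\subsection{Derived stacks}

\begin{theorem}\label{derived}
Let $R$ be any commutative ring, and let $F:s\Alg_R \to \bS$ be a homotopy-preserving \'etale hypersheaf for which $\pi^0F$ is $n$-truncated and preserves filtered colimits. Then $F$ is a geometric derived stack if and only if the following conditions hold:
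\begin{enumerate}
\item $F$ is nilcomplete;
\item $F$ has an obstruction theory;
\item for every family of discrete Henselian local $R$-algebras $A_i$ with the same separably closed residue field $k$, the map
\[
F\Big(\prod\nolimits_kA_i\Big) \to \prod\nolimits_{F(k)}F(A_i)
\]
is an equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are necessary by Theorem \ref{hag} and Proposition \ref{necessary}. If they hold, then Lemma \ref{obs} shows that $\pi^0F$ satisfies the conditions of Theorem \ref{main}. Thus $\pi^0F$ is geometric, and Theorem \ref{hag} shows that $F$ is a geometric derived stack.
\end{proof}

\end{document}
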